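\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Mb}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
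\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\im}{Im}

\title{The essential singularity of percolation\\ in the planar Brownian loop soup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the near-critical behavior of the planar Brownian loop soup, with the exact constant. If only the loops with diameter between $\eps$ and $1$ are kept, then the critical intensity for percolation is
\[
\frac12+\frac{3\pi^2+o(1)}{\log^2\eps}.
\]
Equivalently, the characteristic length at intensity $\alpha\downarrow1/2$ is $\exp\big((\pi\sqrt3+o(1))/\sqrt{\alpha-1/2}\big)$.

This follows from an asymptotic formula for the boundary two-arm probability, valid in every simply connected domain when the intensity depends on the scale and stays close to $1/2$. The formula is governed by the Riccati equation $g'=g^2+V/3$, where $V$ is the rescaled excess intensity. Percolation sets in when the solution blows up.
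\end{abstract}

\tableofcontents

\section{Introduction}

The Brownian loop soup with intensity $\alpha$ is a Poisson process of planar loops, whose intensity measure is $\alpha$ times the Brownian loop measure $\mu$ \cite{LW}. Sheffield and Werner \cite{SW} proved that its clusters undergo a phase transition at $\alpha=1/2$ (we normalize $\mu$ as in \cite{Lupu}). Above this value there is a single cluster. For $\alpha\le1/2$, the outer boundaries of the outermost clusters in a simply connected domain form a conformal loop ensemble CLE$_\kappa$, where $\kappa\in(8/3,4]$ and
\begin{equation}\label{eq:kappa}
\alpha=\frac12-\frac{3(4-\kappa)^2}{4\kappa}.
\end{equation}

The phase $\alpha\le1/2$ is well understood. In particular, Gao, Nolin and Qian \cite{GNQ} estimate two-arm and four-arm probabilities of CLE$_\kappa$ up to constants. The boundary two-arm exponent and the interior four-arm exponent are
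\[
\xi_2^+=\frac8\kappa-1,\qquad \xi_4=\frac{(12-\kappa)(\kappa+4)}{8\kappa}.
\]
Such estimates control the contacts between clusters, and they are used for this purpose in \cite{GNQ1,GNQ2,BGNQ}. Since the work of Kesten \cite{Kesten}, a main role of the four-arm exponent has been to describe a model \emph{near} its critical point: the characteristic length should diverge with exponent $1/(2-\xi_4)$. For the critical loop soup, however, $\xi_4=2$ and $\xi_2^+=1$. Both exponents are marginal, and Kesten's relation only suggests a divergence faster than any power.

A characteristic length appears once the small loops are removed. Lupu \cite{Lupu} showed that for every $\alpha>1/2$, the Brownian loops of diameter at least $\eps$ cross a given rectangle with probability tending to $1$ as $\eps\to0$. He deduced that the random walk loop soup percolates, even when the diameters of its loops are bounded. The argument says nothing about how small $\eps$ has to be. Soups without small loops are also studied in \cite{BCL} and, on a cylinder, in \cite{Eng}.

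By \eqref{eq:kappa}, both exponents have a square-root singularity at $\alpha=1/2$. In physics, this is the sign that two renormalization fixed points merge and disappear, which produces an essential singularity of the correlation length \cite{CNS,KLSS}. For the Potts model as $q\downarrow4$, such a singularity was established through the Bethe ansatz \cite{DGHMT}. No exact solution is known for the loop soup above $1/2$. In this paper we prove that the same mechanism governs the loop soup, and we find the constant.

\subsection{The critical intensity}

Consider the loops in the plane whose diameter lies in $[\eps,1]$. Let $\alpha_c(\eps)$ be the infimum of the intensities at which they form an unbounded cluster. It follows from \cite{SW,Lupu} that $\alpha_c(\eps)\to1/2$. Our main result is the following.

\begin{theorem}\label{thm:main}
As $\eps\to0$,
\[
\alpha_c(\eps)=\frac12+\frac{3\pi^2+o(1)}{\log^2\eps}.
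\]
Equivalently, let $L(\alpha)$ be the infimum of those $L$ for which the loops with diameter in $[1,L]$ percolate at intensity $\alpha$. Then, as $\alpha\downarrow1/2$,
\[
\log L(\alpha)\sim\pi\sqrt{\frac{3}{\alpha-1/2}}.
\]
\end{theorem}

We only treat Brownian loops. We expect the same constant for the random walk loop soup, but we do not prove this.

\subsection{Two-arm events in the near-critical window}

Let $V:(-\infty,0]\to\Rb$ be continuous and equal to $0$ near $-\infty$, and let $\ell$ be large. In a simply connected domain $D$ of diameter at most $1$, let $\Lc_V$ be the soup in which a loop $\gamma$ has intensity
\[
\frac12+\frac1{\ell^2}\,V\Big(\frac{\log\diam\gamma}{\ell}\Big).
\]
Let $f$ be a conformal map from the upper half-plane $\Hb$ onto $D$, and put $\delta(z)=\dist(f(z),\partial D)$. Let $\mathcal A(f,\rho)$ be the event that a chain of loops joins $f(\{|z|\le1\})$ to $f(\{|z|\ge e^\rho\})$.

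\begin{theorem}\label{thm:riccati}
There is a universal constant $c_*\in(0,\infty)$ such that the following holds. Suppose that the solution of
\begin{equation}\label{eq:riccati}
g'=g^2+\frac V3,\qquad g=0\text{ near }-\infty,
\end{equation}
exists on $(-\infty,0]$. Then for every $a>0$, as $\ell\to\infty$, uniformly in $f$ and in $\rho\in[\sqrt\ell,a\ell]$,
\[
\Pb\big(\mathcal A(f,\rho)\text{ holds for }\Lc_V\big)=(c_*+o(1))\exp\bigg(-\rho+\frac2\ell\int_0^\rho g\Big(\frac{\log\delta(ie^u)}{\ell}\Big)\,du\bigg).
\]
\end{theorem}

Thus the boundary two-arm exponent at scale $e^{j\ell}$ is $1-2g(j)/\ell$. For example, start from the critical soup in a disk, and add the intensity $s/\ell^2$ to the loops of diameter at least $e^{-\ell}$, where $0<s<3\pi^2/4$. By monotonicity in $V$, the theorem shows that the two-arm probability from scale $e^{-\ell}$ to scale $1$ is multiplied by $1/\cos^2\sqrt{s/3}+o(1)$. Removing the small loops amounts to starting \eqref{eq:riccati} from $-\infty$. The solution with $V=s$ then blows up after time $\pi\sqrt{3/s}$, which explains Theorem~\ref{thm:main}.

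Let us outline the proof of Theorem~\ref{thm:riccati}. As in \cite{Kesten}, we differentiate with respect to the intensity and count pivotal loops. After one of the two clusters has been explored, what remains is a two-arm probability in its complement. The resulting equation is therefore closed, provided that all simply connected domains are allowed. Since $\xi_2^+=1$, the pivotal loops are distributed along the explored cluster according to harmonic measure. Makarov's theorem \cite{Makarov} then converts conformal scales into Euclidean ones.

The coefficient in the equation is an average over the local shapes of the cluster boundary. Most of the work is to show that these shapes are those of SLE$_4$, so that the coefficient is a universal constant. This step plays the role of the ratio limit theorems of \cite{GPS}. We do not compute the constant directly. We read it off from the value of $\xi_2^+$ for $\alpha<1/2$.

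\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects notation and known facts, and Section~\ref{sec:crit} concerns the critical soup. Section~\ref{sec:apriori} gives estimates for near-critical soups under a provisional assumption. Section~\ref{sec:local}, the main part of the paper, describes their local structure. We prove Theorem~\ref{thm:riccati} in Section~\ref{sec:riccati}, where the assumption is removed, and Theorem~\ref{thm:main} in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conformal geometry}

A \emph{chart} is a conformal map $f$ from $\Hb$ onto a domain $D$ of diameter at most $1$. We use it to identify $D$ with $\Hb$. Since $\mu$ is conformally invariant, the chart is only needed to measure distances in $D$, which we call \emph{Euclidean}. Distances without a qualifier are measured in $\Hb$. For a point $z$ we put $j(z)=\ell^{-1}\log\delta(z)$. For a loop $\gamma$ of Euclidean diameter $r$ we put $j(\gamma)=\ell^{-1}\log r$.

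We write $H_r=\{z\in\overline\Hb:|z|\le r\}$ and $H^r=\{z\in\overline\Hb:|z|\ge r\}$. A \emph{half-plane} is a M\"obius image of $H_1$. The hyperbolic distance is $d_h$, and the hyperbolic area is $m(dz)=y^{-2}dx\,dy$, where $z=x+iy$. We write $\Bb(z,n)$ for hyperbolic balls, and $\Bb_z=\Bb(z,1)$. We fix a maximal $1$-separated set $\Nc$ for $d_h$.

By Koebe's theorem, $\delta(z)\asymp y|f'(z)|$ and
\begin{equation}\label{eq:koebe}
|\log\delta(z)-\log\delta(z')|\le2d_h(z,z').
\end{equation}
Makarov's inequality (\cite{Makarov}, \cite[Theorem 8.9]{Pom}) gives, for every univalent $f$, for $n\ge1$ and for $p=1,2$,
\begin{equation}\label{eq:makarov}
\int_0^1\Big|\log\frac{\delta(x+ie^{-n})}{e^{-n}\delta(i)}\Big|^{2p}dx\le Cn^p.
\end{equation}

A closed set is \emph{attached} if its union with $\partial\Hb$ is connected on the sphere. Let $\omega(z,S)$ be the probability that Brownian motion from $z$ hits $S$ before $\partial\Hb$. We use the following standard facts, which rest on the Beurling estimate \cite[Chapter 3]{Lawler}.
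\begin{itemize}
\item If $K\subset H_r$ is attached, let $\varphi_K(z)=z+o(1)$ be the conformal map from the unbounded component of $\Hb\setminus K$ onto $\Hb$. It moves points by at most $3r$. It sends points within distance $\theta r$ of $K$ to height at most $C\sqrt\theta\,r$.
\item A connected attached set $S$ lies in a half-plane at hyperbolic distance at least $\log(1/\omega(z,S))-C$ from $z$.
\item If $\theta$ is small, a connected set that meets $H_1$ and has Euclidean diameter at most $\theta\delta(i)$ has diameter at most $C\sqrt\theta$.
\end{itemize}

\subsection{Loop soups}

All our soups have intensity at most $1$, and at most $1/2$ on sufficiently small loops. We write $S\lra T$ if $S$ and $T$ intersect or are joined by a finite chain of loops. The \emph{cluster} $\Cc(S)$ is the closure of the union of $S$ and the loops connected to it. Given $\Cc(S)$, the loops in its complement form a soup with the original intensity. We call this the Markov property. We also use the Mecke formula \cite{LP} and the BK inequality \cite{vdB}.

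A loop is \emph{pivotal} for $S\lra T$ if this event fails and the loop meets both clusters. By Russo's formula \cite[Chapter 19]{LP}, if the intensity varies on a set of finite $\mu$-mass, then the derivative of $\Pb(S\lra T)$ is the expected $\mu$-mass of pivotal loops, weighted by the derivative of the intensity.

The following bounds on $\mu$ are standard.
\begin{itemize}
\item[(L1)] The loops meeting two half-planes at hyperbolic distance $n\ge1$ have mass at most $Ce^{-2n}$.
\item[(L2)] The loops of hyperbolic diameter at least $c$ that meet $\Bb_u$ and $\Bb_v$ have mass at most $Ce^{-2d_h(u,v)}$. Hence those that meet $\Bb_u$ and leave $\Bb(u,n)$ have mass at most $Ce^{-n}$.
\item[(L3)] The loops with Euclidean diameter in $[r,2r]$ that meet a given Euclidean square of side $r$ have mass at most $C$.
\end{itemize}

We often use the following \emph{removal principle}. Let $\Lc^-$ be obtained from a soup $\Lc$ by removing small loops, and let $K$ be the cluster of $S$ in $\Lc^-$. Suppose that $K$ stays away from $T$, but $S\lra T$ in $\Lc$. In a chain from $T$ to $S$, the first loop that meets $K$ must be a removed loop. So the loops of $\Lc$ that avoid $K$ connect $T$ to the neighborhood of $K$ that removed loops can reach. Given $K$, these loops form a soup in the complement of $K$.

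\subsection{SLE}

Let $\kappa\in[3,4]$, let $\alpha$ be given by \eqref{eq:kappa}, and put $\xi=8/\kappa-1$.
\begin{itemize}
\item[(S1)] (Werner and Wu \cite{WW}.) Let $\Rc$ be a one-sided restriction sample of exponent $(6-\kappa)/(2\kappa)$ attached to $\Rb\setminus(-r,r)$, independent of a soup with intensity $\alpha$. Then the boundary of $\Cc(\Rc)$ facing $(-r,r)$ is an SLE$_\kappa$ between $-r$ and $r$. The set $\Rc$ contains $H^{2r}$ with probability at least $c$, and meets $H_{re^{-n}}$ with probability at most $Ce^{-2n}$.
\item[(S2)] (Schramm and Zhou \cite[Section 2]{SZ}.) Consider an SLE$_\kappa$ in a domain that agrees with $\Hb$ in $H_R$, with endpoints outside $H_R$. Map the slit domain at time $t$ onto $\Hb$, fixing $0$ with derivative $1$. Let $u_t,v_t$ be the images of the tip and the target, and put $N_t=|1/u_t-1/v_t|$. Then $N^\xi$ is a local martingale that tends to $0$. For $r\le R/2$, we have $N\le C/r$ until the curve first hits $H_r$, and $N\ge c/r$ at that time.
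\item[(S3)] (Sheffield and Werner \cite{SW}, in the form used in \cite[Section 3]{GNQ}.) Explore a CLE$_4$ along a polygonal path started on the boundary, and trace each loop that the path meets. Stop when the loop being traced first reaches a given closed set. The rest of this loop is then a chordal SLE$_4$ in the unexplored domain. When a loop has been completed, the unexplored components carry independent critical soups.
\end{itemize}
We also use that SLE$_4$ is a simple curve \cite{RS} and is reversible \cite{Zhan}.

\section{The critical soup}\label{sec:crit}

\subsection{Two-arm and proximity estimates}

For fixed $\kappa$, the first lemma is the boundary case of \cite[Proposition 3.2]{GNQ}. We need it uniformly in $\kappa$.

\begin{lemma}\label{lem:twoarm}
Uniformly in $\kappa\in[3,4]$ and $R\ge2$, we have $\Pb(H_1\lra H^R)\asymp R^{-\xi}$.
\end{lemma}

\begin{proof}
By (S2), an SLE$_\kappa$ between $\pm r$ hits $H_1$ with probability comparable to $r^{-\xi}$. The upper bound follows from (S1) with $r=R/2$. For the lower bound, take $r=Re^{n_0}$ and decompose according to the distance from $0$ to $\Rc$. This gives
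\[
cr^{-\xi}\le\Pb(H_1\lra H^R)+C\sum_{n\ge n_0}e^{-2n}(re^{-n})^{-\xi}.
\]
Since $\xi\le5/3$, we conclude by taking $n_0$ large.
\end{proof}

In the rest of this section $\alpha=1/2$. Let $Y_\theta=[-1,1]\times[0,\theta]$. The next lemma adapts a martingale argument from \cite{SZ}.

\begin{lemma}\label{lem:prox}
For $R\ge2$ and $\theta\le1/2$,
\[
\Pb(Y_\theta\lra H^R)\le\frac C{R\log(1/\theta)}.
\]
Consequently, $\Pb(\Bb_z\lra\Bb(z,n)^c)\le C/n$. Moreover, let $S\subset H_2$ be attached, and let $T\subset H^R$ with $R$ large. Then replacing $S$ by its $\theta$-neighborhood increases $\Pb(S\lra T)$ by at most $C/(R\log(1/\theta))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:twoarm} and a covering, we may assume that $\theta$ is small and $R$ is large. By (S1), it suffices to bound the probability that an SLE$_4$ between $\pm R/2$ meets $Y_\theta$. After a M\"obius map, the curve runs from $0$ to $\infty$ and must come within $h=C\theta/R$ of $[1-v,1+v]$, where $v=C/R$.

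Let $Z_t$ be the centered Loewner map. As $\kappa=4$, the process $M_t=\log(Z_t(1+2v)/Z_t(1-v))$ is a nonnegative local martingale, and $M_0\le Cv$. Consider the first time at which the tip is within $h$ of a point $x$ of the interval. Every path from $[1+2v,\infty)$ to $[0,x]$, or to the right side of the curve, crosses the half-annulus of radii $h$ and $v$ around $x$. So the extremal distance between these two arcs is at least $\pi^{-1}\log(v/h)$. By Teichm\"uller's bound \cite[Chapter 4]{Ahlfors}, it is at most $\pi^{-1}\log(16Z_t(1+2v)/Z_t(x))$. Hence $M_t\ge\log(v/16h)$, and optional stopping gives the first claim.

The second claim follows by covering a neighborhood of the boundary with boundedly many M\"obius images of $Y_\theta$. For the third, a chain that reaches the neighborhood of $S$ but not $S$ lives in $\Hb\setminus S$. We apply $\varphi_S$ and use the first claim.
\end{proof}

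\subsection{Ratio limits}

\begin{lemma}\label{lem:ratio}
There are a constant $c_0>0$ and a function $w$ on bounded attached sets, homogeneous of degree $1$ and with $w(H_1)=1$, such that the following holds. In the setting of {\rm(S2)}, an SLE$_4$ hits an attached set $S\subset H_1$ with probability $c_0N_0(w(S)+o(1))$, uniformly as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $p_b(S)$ be the probability that an SLE$_4$ between $\pm2b$ hits $S$. Fix $b$ large, let $R\ge Cb$, and stop the given curve when $N=1/b$. This happens with probability $bN_0$, and until then the curve avoids $H_{cb}$. At that time, there is a conformal map $\phi$ of the slit domain onto $\Hb$ with $\phi(0)=0$ and $\phi'(0)=1$ that sends the tip and the target to $\{\pm2b\}$. By reflection, $\phi$ is univalent in the disk of radius $cb$, so it moves the points of $H_1$ by $O(1/b)$.

By reversibility, the hitting probability equals $bN_0\Eb[p_b(\phi(S))]$. By (S1) and the last claim of Lemma~\ref{lem:prox}, we have $|p_b(\phi(S))-p_b(S)|\le C/(b\log b)$. So the hitting probability is $N_0(bp_b(S)+O(1/\log b))$. Applied to the SLE$_4$ between $\pm2b'$, this shows that $bp_b(S)$ converges uniformly in $S$. We call the limit $c_0w(S)$.
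\end{proof}

We need a version for the soup in which connections may also use given curves. Let $R\le M\le\infty$, and consider a critical soup in the interior of $H_M$. Let $O$ be a finite family of curves, each of which meets the boundary of $H_M$ and avoids the interior of $H_R$. Suppose that $O$ is divided into classes, that intersecting curves belong to the same class, and that one class is marked. We say that $S$ is \emph{linked} if it is joined to the marked class by a chain made of loops and of classes.

\begin{lemma}\label{lem:core}
There is a bounded function $\eps(R)$, tending to $0$ as $R\to\infty$, with the following property. For every $M$ and $O$, there is a number $v$ such that for all $r\le1$ and all attached $S\subset H_r$,
\[
|\Pb(S\text{ is linked})-v\,w(S)|\le\eps(R)\,r/R.
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is large and, by approximation, that the curves are polygonal. Explore the CLE$_4$ along the marked curves. Whenever a completed loop meets a new class, add the curves of that class to those still to be followed. Stop when the loop being traced first reaches $H_{\sqrt R}$. This happens with probability at most $C/\sqrt R$. If it does not happen, then $S$ is not linked.

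By (S3) and Lemma~\ref{lem:ratio}, the rest of the loop hits $S$ with probability $c_0N_0(w(S)+o(r))$, where $N_0\le C/\sqrt R$. If it misses $S$ and $S$ is linked, then another cluster joins $S$ to $H^R$. This has conditional probability at most $Cr/R$. So we may take $v=c_0\Eb[N_0]$, with $N_0=0$ if the exploration does not stop.
\end{proof}

Take $M=\infty$, let $O$ be the half-circle of radius $R$, and let $S=H_r$. Lemmas~\ref{lem:core} and~\ref{lem:twoarm} then show that
\begin{equation}\label{eq:cstar}
c_*:=\lim_{\rho\to\infty}e^\rho\,\Pb(H_1\lra H^{e^\rho})\quad\text{exists in }(0,\infty).
\end{equation}

\subsection{SLE$_4$ seen from harmonic measure}

Let $\Sc$ be the compact space of univalent functions on $\Hb$ with $f(i)=0$ and $f'(i)=1$. The \emph{scenery} of a univalent function $f$ at $z=x+iy$ is the element of $\Sc$ given by
\[
f_z(\zeta)=\frac{f(x+y\zeta)-f(z)}{yf'(z)}.
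\]
Given a probability measure $\Pi$ on $\Sc$ and a sequence $y_n\to0$, we say that $f$ is \emph{equidistributed} on an open interval if
\[
\int_IF(f_{x+i\lambda y_n})\,dx\to\Pi(F)\,|I|
\]
for every compact subinterval $I$, every $\lambda>0$ and every $F\in C(\Sc)$. The convergence is then locally uniform in $\lambda$, by equicontinuity. Hence the property is preserved by real-analytic changes of parameter, and by maps that are conformal near the image of the interval. It is therefore a conformally invariant property of one side of an arc.

\begin{proposition}\label{prop:scenery}
One can choose $\Pi$ and $(y_n)$ so that, almost surely, the right side of SLE$_4$ is equidistributed.
\end{proposition}

\begin{proof}
Consider the reverse Loewner flow $df_t(z)=-2\,dt/f_t(z)-2\,dB_t$, with filtration $(\mathcal F_t)$. For fixed $t$, the map $f_t$ sends $\Hb$ onto the complement of an SLE$_4$ run until time $t$, and it is continuous up to the boundary \cite{RS}. A point $x>0$ reaches $0$ at a time $\tau_x$, which is strictly increasing in $x$. After that time, its image lies on the right side of the curve. Let $X(x,y)$ be the scenery of $f_{\tau_x+1}$ at $x+iy$. The flow after any time $t>\tau_x$ is univalent near $f_t(x)$. So replacing $\tau_x+1$ by such a time changes $X(x,y)$ by $o(1)$ as $y\to0$.

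Put $Z_t=f_t(x)$ and $\theta_t=yf_t'(x)/Z_t$. In the clock $\int dt/Z_t^2$, the process $\log\theta_t$ is a Brownian motion with variance $4$ and drift $6$. Let $\tau<\tau_x$ be the first time at which $\theta_t$ equals a small number $\theta$. Then $\Eb\int_0^\tau\theta_tZ_t^{-2}dt\le C\theta$. On the other hand, with $e_t=f_t(x+y\zeta)/Z_t-1$,
\[
\partial_t\log\frac{e_t}{\theta_t\zeta}=-\frac2{Z_t^2}\,\frac{e_t}{1+e_t}.
\]
Hence $f_\tau(x+y\zeta)=Z_\tau(1+\theta\zeta(1+o(1)))$ in probability as $\theta\to0$, locally uniformly in $\zeta$.

After time $\tau$, the flow rescaled by $Z_\tau$ is an independent copy of the original one. So, for any stopping time $t<\tau_x$, the conditional law of $X(x,y)$ given $\mathcal F_t$ is, as $y\to0$, close to the law of $X(1,\theta)$. The error vanishes as $\theta\to0$. It follows that the law of $X(1,\theta)$ converges to a limit $\Pi$, and that these conditional laws converge to $\Pi$ as well.

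Now let $x<x''<x'$. As $y\to0$, the variable $X(x,y)$ is asymptotically $\mathcal F_{\tau_{x''}}$-measurable, whereas $X(x',y)$ is asymptotically independent of this $\sigma$-algebra. Thus $\int_IF(X(x,\lambda y))\,dx\to\Pi(F)|I|$ in $L^2$. A diagonal subsequence gives almost sure convergence for a countable dense family of $(F,I,\lambda)$, and hence for all of them.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

Fix $V$, vanishing on $(-\infty,-J]$, and write $\Lc_t=\Lc_{tV}$ for $t\in[0,1]$. In this section and the next, we assume that for some constant $\Lambda$,
\begin{equation}\label{eq:H}\tag{H}
\Pb(H_1\lra H^{e^\rho}\text{ in }\Lc_t)\le\Lambda e^{-\rho}\quad\text{for every chart and every }\rho\le\ell.
\end{equation}
Constants may depend on $V$ and $\Lambda$, and $\ell$ is large. Unless stated otherwise, $o(1)$ refers to $\ell\to\infty$ and is uniform in the chart, in $t$ and in $\rho$. The estimates of this section hold for every soup whose intensity is at most that of $\Lc_t$.

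\begin{lemma}\label{lem:decouple}
There is $\sigma=C(\Lambda)/\ell$ such that, with $\bar\tau(\rho)=e^{-(1-\sigma)\rho}$, the following hold.
\begin{enumerate}
\item[(a)] $\Pb(H_1\lra H^{e^\rho})\le C\bar\tau(\rho)$ for all $\rho\ge0$. In particular, $\Pb(\Bb(z,2)\lra T)\le C\omega(z,T)^{1-\sigma}$ for every connected attached set $T$.
\item[(b)] Let $H',H''$ be half-planes with disjoint interiors. Let $S'\subset H'$ and $S''\subset H''$ be half-planes at hyperbolic distances $\rho'$ and $\rho''$ from $\partial H'$ and $\partial H''$. If the event $E$ depends only on the loops contained in neither $H'$ nor $H''$, then
\[
\Pb(E,\ S'\lra\partial H',\ S''\lra\partial H'')\le C\,\Pb(E)^{1/4}\,\bar\tau(\rho')\bar\tau(\rho'').
\]
The loops contained in neither half-plane may have any intensity at most $1$, and $H''$ may be omitted.
\end{enumerate}
\end{lemma}

\begin{proof}
In coordinates where $H'=H_1$ and $S'=H_{e^{-\rho'}}$, let $e^{-k'}$ be the distance from $0$ to the loops that are not contained in $H'$. Define $k''$ in the same way. By (L1), applied to one loop or to two distinct loops, $\Pb(k'\ge n',k''\ge n'')\le Ce^{-2n'-2n''}$. Hence
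\begin{equation}\label{eq:moment}
\Eb\big[e^{3(k'+k'')/2}\big]\le C.
\end{equation}
Let $\tau(u)$ be the supremum over charts of $\Pb(H_1\lra H^{e^u})$, with $\tau(u)=1$ for $u\le0$. Given the loops contained in neither half-plane, both connections occur with probability at most $\tau(\rho'-k')\tau(\rho''-k'')$.

Take $H'$ and $H''$ complementary. We find that $M(\rho)=\sup_{u\le\rho}e^u\tau(u)$ satisfies $M(\rho'+\rho'')\le CM(\rho')M(\rho'')$. Together with \eqref{eq:H}, this proves (a). Then (b) follows from \eqref{eq:moment} and H\"older's inequality.
\end{proof}

Let $\Ex(T,W)$ be the mass of the Brownian excursions from $T$, in the complement of $T$, that reach $W$. It is increasing in the domain. For a Euclidean square $b$, we write $nb$ for the concentric square that is $n$ times larger.

\begin{lemma}\label{lem:count}
Let $T$ be connected and attached, and let $W$ be disjoint from $T$.
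\begin{enumerate}
\item[(a)] Let $r'>0$. The sum of $\omega(z,T)^{1-\sigma}$ over all $z\in\Nc$ with $\Bb_z\subset W$ and $r'\le\delta(z)<2r'$ is at most $C(r')^{-2\sigma}\Ex(T,W)^{1-\sigma}$.
\item[(b)] Consider a family of squares $b$ in a Euclidean grid of mesh $r\ge e^{-C\ell}$, all within Euclidean distance $Cr$ of $\partial D$. Suppose that $W$ contains $C'b\cap D$ for each of them, where $C'$ is a large constant. Then the expected number of squares such that $\Cc(T)$ meets $5b$ is at most $C\Ex(T,W)^{1-\sigma}$. The expected number of squares such that $\Cc(T)$ crosses $7b\setminus5b$ within $\{\delta\le r/L\}$ is at most $L^{-1/2}$ times this bound.
\end{enumerate}
\end{lemma}

\begin{proof}
By time reversal, $\omega(z,T)\le C\Ex(T,\Bb_z)$. Each time an excursion visits one of the balls in (a), it has a probability at least $c$ to be killed within Euclidean distance $Cr'$. So it visits a bounded number of them on average, and $\sum_z\omega(z,T)\le C\Ex(T,W)$. There are at most $C(r')^{-2}$ such balls, so H\"older's inequality gives (a).

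If $\Cc(T)$ meets $5b$, then it crosses $7b\setminus5b$. The balls $\Bb_z$, $z\in\Nc$, that meet this crossing satisfy $\sum\delta(z)/r\ge c$. Each $z$ serves boundedly many squares. By Lemma~\ref{lem:decouple}(a) and part (a), the expected number of squares is at most
\[
C\sum_{r'}\frac{r'}r\,(r')^{-2\sigma}\Ex(T,W)^{1-\sigma},
\]
where $r'\le Cr$ is dyadic. For the last claim, only $r'\le Cr/L$ appears. Since $r^{-2\sigma}\le C$, this proves (b).
\end{proof}

\begin{lemma}\label{lem:pivotal}
Let $S$ and $T$ be connected attached sets with $d_h(S,T)\ge10$. Let $\Omega$ be the set of $v\in\Nc$ such that $\Bb_v$ is not contained in the interior of $S\cup T$, and put
\[
\Sigma(S,T)=\sum_{v\in\Omega}\big(\omega(v,S)\omega(v,T)\big)^{1-\sigma}.
\]
Call a loop \emph{short} if its hyperbolic diameter is less than a suitable small constant.
\begin{enumerate}
\item[(a)] The pivotal loops that are not short have expected mass at most $C\Sigma(S,T)$.
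\item[(b)] Let $d_h(v,T)\ge5$ and $r\ge e^{-J\ell}$. Given $\Cc(S)$, the short pivotal loops that meet $\Bb_v$ and have Euclidean diameter in $[r,2r]$ have expected mass at most
\[
C\,\omega(v,T)^{1-\sigma}\,\one\{\Cc(S)\cap\Bb(v,2)\ne\emptyset\}.
\]
\end{enumerate}
Consequently, the pivotal loops with $j(\gamma)\ge-J$ have expected mass at most $C\ell\,\Sigma(S,T)$.
\end{lemma}

\begin{proof}
A pivotal loop meets $\Cc(S)$ in some $\Bb_u$ and $\Cc(T)$ in some $\Bb_v$, with $u,v\in\Omega$. By the Markov property and (L2), the expected mass in (a) is at most
\[
C\sum_{u,v\in\Omega}\omega(u,S)^{1-\sigma}e^{-2d_h(u,v)}\omega(v,T)^{1-\sigma}.
\]
The function $\omega(\cdot,T)^{1-\sigma}$ is superharmonic. So its sum over those $v$ with $n\le d_h(u,v)<n+1$ is at most $Ce^n\omega(u,T)^{1-\sigma}$. This proves (a).

For (b), apply Lemma~\ref{lem:count}(b) in the component of the complement of $\Cc(S)$ that contains $T$, with $W=\Bb(v,3)$. Then use (L3) and $\Ex(T,W)\le C\omega(v,T)$. Finally, every $v$ is at distance at least $5$ from $S$ or from $T$. The last claim follows by symmetry, by summing over the $O(\ell)$ dyadic values of $r$.
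\end{proof}

For $S=H_1$ and $T=H^{e^\rho}$, we have $\omega(v,S)\omega(v,T)\asymp e^{-\rho}\sin^2(\arg v)$ when $2\le|v|\le e^\rho/2$. The two ends contribute $O(\bar\tau(\rho))$ to the sum. Hence
\begin{equation}\label{eq:Sigma}
\Sigma(H_1,H^{e^\rho})\le C\rho\,\bar\tau(\rho).
\end{equation}

\begin{lemma}\label{lem:ncprox}
Let $\rho\ge\sqrt\ell$. The following hold as $\ell\to\infty$ and then $\theta\to0$ or $n\to\infty$.
\begin{enumerate}
\item[(a)] $\Pb(Y_\theta\lra H^{e^\rho})=o(\bar\tau(\rho))$. The same holds for any $\rho$ larger than a suitable constant.
\item[(b)] $\Pb(\Bb(z,k)\lra\Bb(z,n)^c)\to0$ for each fixed $k$.
\item[(c)] The probability that a chain of distinct loops starts in $H^{e^\rho}$, meets $\Bb_i$, and leaves $\Bb(i,n)$ with the same loop or a later one, is $o(\bar\tau(\rho))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_0$ be a large constant. Interpolate between the profiles $\min(tV,0)$ and $tV$. The first soup is dominated by the critical one, and all intermediate soups are dominated by $\Lc_t$. So Lemma~\ref{lem:prox}, Russo's formula and Lemma~\ref{lem:pivotal} give
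\[
\Pb(Y_\theta\lra H^{R_0})\le\frac C{\log(1/\theta)}+\frac{C(\theta)}\ell.
\]
This implies (b) by a covering, and (a) by Lemma~\ref{lem:decouple}(b).

For (c), suppose first that the loop meeting $\Bb_i$ lies in $\Bb(i,k)$. Then $H^{e^\rho}\lra\Bb(i,k)$ and $\Bb(i,k)\lra\Bb(i,n)^c$ occur disjointly, and we use the BK inequality and (b). By (L2) and Lemma~\ref{lem:decouple}(b), the other case has probability at most $Ce^{-k/4}\bar\tau(\rho)$. Let $n\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Local structure of near-critical clusters}\label{sec:local}

We keep the assumption \eqref{eq:H}. In this section $\rho\le a\ell$, and constants may depend on $a$. In particular, $\bar\tau(\rho)\le Ce^{-\rho}$.

\subsection{A cluster coming from far away}

We call a soup \emph{locally critical} if its intensity is at most that of $\Lc_t$ and if, for all fixed $M$ and $\theta$, it is $1/2+o(1)$ on the loops that meet $H_M$ and have diameter at least $\theta$. These loops have finite mass. The soup $\Lc_t$ is locally critical in every chart.

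\begin{proposition}\label{prop:factor}
Consider a locally critical soup, and let $\rho\to\infty$ with $\ell$. Uniformly in attached sets $S\subset H_1$ and closed sets $T\subset H^{e^\rho}$,
\[
\Pb(S\lra T)=w(S)\,\Pb(H_1\lra T)+o(e^{-\rho}).
\]
\end{proposition}

\begin{proof}
Choose $M\ll M_1\ll M_2\ll M_3$, then $\theta$ small, then $\ell$ large. We modify the soup in three steps. Each step changes $\Pb(S\lra T)$ by an arbitrarily small multiple of $e^{-\rho}$.

\emph{Step 1.} Remove the loops that meet $H_{M_2}$ and have diameter less than $\theta$. Let $K$ be the cluster of $S$ in what remains, and use the removal principle. The set $K$ leaves $H_{M_3}$ with probability at most $C/M_3$. Given $K$, the loops avoiding it connect $T$ to $H_{2M_2}$ with probability at most $CM_2e^{-\rho}$. So this case is negligible. If $K\subset H_{M_3}$, we apply $\varphi_K$ and Lemma~\ref{lem:ncprox}(a).

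\emph{Step 2.} Set the intensity to exactly $1/2$ on the remaining loops that meet $H_{M_2}$. The two soups can be coupled so that these loops agree with probability $1-o(1)$. By Lemma~\ref{lem:decouple}(b), the cost is $o(e^{-\rho})$.

\emph{Step 3.} Add the loops of diameter less than $\theta$ that are contained in $H_M$, with intensity $1/2$. Let $K$ be the cluster of $S$ before the addition. As in Step 1, the case $K\not\subset H_{M_1}$ costs at most $C(M/M_1)e^{-\rho}$. Otherwise, the loops avoiding $K$ must connect its $\theta$-neighborhood to $H^{M_2}$. This event only involves loops that meet $H_{M_2}$, whose intensity is at most $1/2$. By Lemma~\ref{lem:prox}, its probability tends to $0$ with $\theta$. We conclude with Lemma~\ref{lem:decouple}(b).

The soup inside $H_M$ is now exactly critical. Condition on the other loops. Finitely many of them meet $H_M$, and they form the family $O$ of Lemma~\ref{lem:core}. The classes record the connections made by the conditioned loops, and the marked class is the one connected to $T$. Let $k'$ and $k''$ be as in \eqref{eq:moment} for the half-planes $H_M$ and $H^M$. Lemma~\ref{lem:core} applies with $R=Me^{-k'}$, and the marked class is nonempty with conditional probability at most $CMe^{k''-\rho}$ given $k',k''$. Hence there is $\bar v$, not depending on $S$, such that
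\[
|\Pb(S\lra T)-\bar v\,w(S)|\le Ce^{-\rho}\,\Eb\big[\eps(Me^{-k'})\,e^{k'+k''}\big].
\]
By \eqref{eq:moment}, the expectation tends to $0$ as $M\to\infty$. It remains to compare with the case $S=H_1$.
\end{proof}

We turn this into a statement about the shape of the cluster. For a connected closed set $\Cc$ of diameter at least $1$, put $u_\Cc=\omega(\cdot,\Cc)$. By the Beurling estimate, these functions are locally H\"older continuous with exponent $1/2$, uniformly in $\Cc$. Their closure $\Uc$ for locally uniform convergence on $\Hb$ is therefore compact. A \emph{test function} is a continuous function on $\Uc$ that vanishes when $u(i)$ is small enough.

\begin{corollary}\label{cor:bubble}
There is a measure $\nu$ on $\Uc\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item[(a)] In the setting of Proposition~\ref{prop:factor}, let $T$ be connected with diameter at least $1$. Then for every test function $\Psi$,
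\[
\Eb[\Psi(u_{\Cc(T)})]=\nu(\Psi)\,\Pb(H_1\lra T)+o(e^{-\rho}).
\]
\item[(b)] For $\nu$-almost every $u$, the boundary of $\{u<1\}$ in $\Hb$ is locally a simple arc, equidistributed on the side $\{u<1\}$.
\item[(c)] In the setting of {\rm(a)}, $\Pb(\Bb(i,1/5)\lra T)\ge c\,\Pb(H_1\lra T)-o(e^{-\rho})$, where $c$ is universal.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $u=u_{\Cc(T)}$. The moment $\Eb[u(i)^2u(z_1)\cdots u(z_n)]$ is the probability that $n+2$ independent Brownian paths, stopped on $\Rb$, all meet $\Cc(T)$. Each path leaves $H_L$ with probability $O(1/L)$, and $\Cc(T)$ meets $H_L$ with probability $O(Le^{-\rho})$. As there are at least two paths, the cases in which one of them leaves $H_L$ contribute $O(e^{-\rho}L^{-1}\log L)$. In the other cases, the paths are attached subsets of $H_L$, so inclusion--exclusion and Proposition~\ref{prop:factor} apply. By the Stone--Weierstrass theorem, this proves (a).

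The same argument with Lemma~\ref{lem:ratio} shows that $\nu$ is also the limit, as $b'\to\infty$, of $b'/c_0$ times the law of $u_{\Cc}$, where $\Cc$ is the SLE$_4$ between $\pm2b'$ together with everything above it. Fix $L$ and $b\gg L$, and stop the curve when $N=1/b$, as in the proof of Lemma~\ref{lem:ratio}. Inside $H_L$, it is the image under $\phi^{-1}$ of an independent SLE$_4$ between $\pm2b$. By reversibility, we may orient the latter so that $0$ lies on its right. The maps $\phi^{-1}$ belong to a compact family, so this description passes to the limit along a subsequence. Proposition~\ref{prop:scenery} now gives (b).

The description also shows that $\nu$ charges the open set of functions that are not harmonic in the interior of $\Bb(i,1/5)$. If $u_\Cc$ is such a function, then $\Cc$ meets this ball. This gives (c).
\end{proof}

\subsection{The boundary of the explored cluster}

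Until the end of Section~\ref{sec:local} we consider $\Lc_t$, with $\rho\ge\sqrt\ell$. We put $T=H^{e^\rho}$ and $K=\Cc(H_1)$, and we write $e^k=\sup_K|z|$. We say that $K$ is \emph{central} if $\sqrt\ell\le k\le\rho-\sqrt\ell$.

\begin{lemma}\label{lem:regular}
Call $v\in\Omega$ \emph{irregular} if $K$ meets $\Bb(v,2)$, and either $K$ is not central or $d_h(v,ie^k)\ge\ell^{1/4}$. Then
\[
\Eb\sum_{v\text{ irregular}}\omega(v,T)^{1-\sigma}=o(\ell e^{-\rho}).
\]
\end{lemma}

\begin{proof}
The probability that $K$ meets $\Bb(v,2)$ is at most $C\omega(v,H_1)^{1-\sigma}$. As in \eqref{eq:Sigma}, the points $v$ for which $\log|v|$ is within $2\sqrt\ell$ of $0$ or $\rho$ contribute $O(\sqrt\ell e^{-\rho})$. Put $n=\ell^{1/4}/4$. The points with $\sin(\arg v)\le e^{-n}$ contribute $O(\ell e^{-n-\rho})$. For the other irregular points, $k\ge\log|v|+n$. This event and the event that $K$ meets $\Bb(v,2)$ occur together with probability at most
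\[
C\,\omega(v,H_1)^{3(1-\sigma)/4}\,\bar\tau(\log|v|+n)^{1/4}.
\]
So these points contribute $O(\ell e^{-n/5-\rho})$.
\end{proof}

Let $K$ be central. Then $f^K=f\circ\varphi_K^{-1}$ is a chart of the component $U$ of $D\setminus K$ that contains $T$. We write $\delta^K$ and $j^K$ for the corresponding functions. The boundary of $K$ is sent by $\varphi_K$ to an interval $I_K$, of length comparable to $e^k$. Put
\[
\Zc_K=\big\{x+iy:\ x\in I_K,\ \ \ell^{2/3}\le k-\log y\le5(J+1)\ell\big\},
\]
and define a measure on pairs $(K,z)$ by
\[
\Mb[\phi]=\frac1{\ell^2}\,\Eb\bigg[\one\{K\text{ central}\}\int_{\Zc_K}\phi(K,z)\,\frac{dx\,dy}y\bigg].
\]
By Lemma~\ref{lem:decouple}(a), we have $\Eb[e^k;k\le\rho]\le C\ell$. So $\Mb$ has bounded mass.

Outside a set of $\Mb$-mass $o(1)$, the point $z=x+iy$ and its preimage $p=\varphi_K^{-1}(z)$ satisfy
\begin{gather}
j^K(x+iy')=j(ie^k)-\ell^{-1}(k-\log y')+o(1)\quad\text{for all }y'\in[y,e^k],\label{eq:typ1}\\
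d_h(p,ie^k)\le\tfrac12\ell^{1/3}\qquad\text{and}\qquad\delta^K(z)\le e^{-2\sqrt\ell}\,\delta(p).\label{eq:typ2}
\end{gather}
Indeed, \eqref{eq:typ1} follows from \eqref{eq:makarov} at finitely many heights, together with \eqref{eq:koebe}. Next, \eqref{eq:makarov} for $\varphi_K^{-1}$ and the Beurling estimate show that, for most $z$, Brownian motion from $p$ has a positive chance to hit $K$ within distance $\exp(k-\ell^{2/3}/4)$ of $p$. The harmonic measure of $K\cap\Bb_v$ from $\infty$ is at most $C\im v\le Ce^\rho\omega(v,T)$. So Lemma~\ref{lem:regular} gives the first half of \eqref{eq:typ2}. The second half follows from the first, \eqref{eq:koebe} and \eqref{eq:makarov}.

The next proposition says that harmonic measure sees the same scenery on $K$ as on SLE$_4$.

\begin{proposition}\label{prop:transfer}
Let $\phi(K,z)$ be uniformly bounded weights that vanish when $j^K(z)\le-J$. Suppose that their oscillation on hyperbolic balls of any fixed radius is $o(1)$. Then for every $F\in C(\Sc)$,
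\[
\Mb\big[\phi\,F(f^K_z)\big]=\Pi(F)\,\Mb[\phi]+o(1).
\]
\end{proposition}

\begin{proof}
Restrict $\Mb$ to the pairs that satisfy \eqref{eq:typ2} and $j^K(z)\ge-J-1$. Pass to a subsequence along which the image of $\Mb$ under $(K,z)\mapsto f^K_z$ converges to a measure $\Pi'$. We claim that $\Pi'$-almost every map is equidistributed in a neighborhood of Lebesgue-almost every real point.

The claim implies the proposition. Indeed, put $F_n(\psi)=\int_0^1F(\psi_{x+iy_n})\,dx$ for $\psi\in\Sc$. For fixed $n$, Fubini's theorem and the assumption on $\phi$ give $\Mb[\phi F]=\Mb[\phi F_n]+o(1)$. By the claim, $F_n\to\Pi(F)$ in $L^1(\Pi')$.

To prove the claim, view $p$ as a point of $D$, and let $r$ be dyadic with $r\le\delta^K(z)<2r$. Discs in this proof are Euclidean. The height $y$ is comparable to the mass of the Brownian excursions from $\infty$ that reach $B(p,r/2)$ before $K$. So, up to constants, $\ell^2\Mb$ is obtained by summing over $r$, integrating against $r^{-2}dp$, and sampling $K$ together with such an excursion $e$.

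\emph{Step 1.} Fix $L$ large. Let $e'$ be the excursion $e$ stopped when it hits $B(p,Lr)$, and let $\Cc'=\Cc(e')$. Given $K$ and $e$, this cluster is formed by the soup in $U$. By Lemma~\ref{lem:count}(b) and the Beurling estimate, it meets $B(p,\sqrt Lr)$ with probability at most $CL^{-1/5}$. We discard this event.

We also discard the event that $\Cc'$ meets $H_{10}$, which has mass $o(1)$. Indeed, the excursions that reach $H_{e^{k/2}}$ have mass $O(e^{k/2})$, and each visits $O(\ell)$ of the relevant hyperbolic balls of $U$ on average. For the other excursions, a cluster would have to join $H_{10}$ to $H^{e^{k/2}}$.

\emph{Step 2.} Now condition on $e'$ and $\Cc'$ instead of $K$. Then $K$ is the cluster of $H_1$ for a soup in the component $U'$ of $D\setminus\Cc'$ that contains $H_1$. Choose a chart of $U'$ in which $p$ is the point $i$ and the old origin is $\infty$, and write $u=u_K$ in this chart. The source $H_1$ now lies between two half-planes, at hyperbolic distances $\rho'$ and $\rho'+C$ from $i$, where $\rho'\ge\sqrt\ell/2$. Since $K$ comes within $2r$ of $p$, we have $u(i)\ge c(L)$.

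The cases with $\rho'\ge C\ell$ are negligible when $C$ is large. Indeed, the total mass of $(r,p,e')$ is $e^{O(\ell)}$, and $K$ reaches the vicinity of $p$ with probability at most $C(L)\bar\tau(\rho')$. In the other cases, let $P'$ be the probability that $K$ reaches the unit half-disk of the new chart. Our soup dominates the one with constant intensity $1/2-C/\ell^2$. So Lemma~\ref{lem:twoarm} gives $P'\ge ce^{-\rho'}$, and Corollary~\ref{cor:bubble} applies with a relative error $o(1)$.

By part (a) of the corollary, the conditional law of $u$ on $\{u(i)\ge c(L)\}$ is asymptotically at most $P'\nu$. By part (c), $P'$ is at most $C$ times the conditional probability that $K$ meets $B(p,Lr)$. Consider the mass of $(p,e',K)$ such that $e'$ avoids $K$ and $K$ meets $B(p,Lr)$. For each $r$, it is at most $C(L)$ times the expected harmonic measure of $K\cap H_{2e^\rho}$, by the Beurling estimate. This is at most $C(L)\ell$, as in \eqref{eq:Sigma}. There are $O(\ell)$ values of $r$. So, off the discarded events, every limit of the law of $u$ under $\Mb$ is at most $C(L)\nu$.

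\emph{Step 3.} Such a limit gives no mass to $\{u(i)=1\}$. To see this, let $x_0$ be the endpoint of $e'$, and let $G$ be the Green's function of $U$. The rest of $e$ reaches $B(p,r/2)$ before $K$ with probability at most $CG(p,x_0)$. As $x_0\notin U'$, a Brownian motion from $p$ must leave $U'$ before it can reach $x_0$. It does so without hitting $K$ with probability $1-u(i)$. The Cauchy--Schwarz inequality and the Beurling estimate then give $G(p,x_0)\le C(L)(1-u(i))^{1/2}$.

Take a joint limit of $u$, of the scenery $f^K_z$, and of the rescaled chart of $U'$. In the limit, $p$ belongs to $\{u<1\}$. The set $K$ stays away from compact subsets of $\{u<1\}$, and it accumulates at every boundary point of this set, since $u$ is not harmonic there. Hence the limiting domain of the scenery and the set $\{u<1\}$ have the same component at $p$ inside $B(p,\sqrt Lr)$. By Corollary~\ref{cor:bubble}(b), the boundary of this component inside the disc consists of equidistributed arcs. Finally, a univalent map is bounded on almost every vertical segment from the real line. Letting $L\to\infty$ proves the claim.
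\end{proof}

\subsection{Counting pivotal loops}

For $z=x+iy$, let $\tau^K(z)$ be the probability that the soup in $U$ connects the half-plane $x+H_y$ of the chart $f^K$ to $T$. We put
\[
q^K(z)=\frac{e^\rho\,\tau^K(z)}{c_*\,y},\qquad q_t(f,\rho)=\frac{e^\rho}{c_*}\,\Pb(H_1\lra H^{e^\rho}\text{ in }\Lc_t).
\]

\begin{proposition}\label{prop:derivative}
There is a universal constant $c_1\ge0$ such that, under \eqref{eq:H} and for $\sqrt\ell\le\rho\le a\ell$,
\[
\partial_tq_t(f,\rho)=c_1\,\Mb\big[V(j^K(z))\,q^K(z)\big]+o(1).
\]
\end{proposition}

\begin{proof}
By Russo's formula, $\ell^2\partial_t\Pb(H_1\lra T)$ is the expected mass of pivotal loops, weighted by $V(j(\gamma))$. We may ignore contributions that are $o(\ell^2e^{-\rho})$. By Lemmas~\ref{lem:pivotal} and~\ref{lem:regular}, we may therefore assume that $K$ is central. We may also keep only the loops that lie in $\Bb(ie^k,\ell^{1/3})$ and whose Euclidean diameter is at most $e^{-\sqrt\ell}$ times their Euclidean distance to $\partial D$.

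Condition on $K$, work in the chart $f^K$, and write $\Cc=\Cc(T)$ and $u=u_\Cc$. A loop that we have kept is pivotal exactly when it meets $\Cc$ and is not contained in $U$. All these loops lie in $H_{Ce^k}$. Put $\Delta=\ell e^{k-\rho}$, so that $\Eb[\Delta;K\text{ central}]=O(\ell^2e^{-\rho})$. Summed over the $O(\ell)$ relevant scales, the bounds of Lemma~\ref{lem:count} with $W=H_{Ce^k}$ are $O(\Delta)$.

\emph{Step 1: sharing each loop among points.} Let $L$ be large and $\theta=e^{-L}$. Let $\chi$ be continuous, with $\one_{[0,1]}\le\chi\le\one_{[0,2]}$. For a loop $\gamma\not\subset U$ of Euclidean diameter $r_\gamma$, put
\[
a(\gamma,z)=\chi\Big(\frac{\dist(f^K(z),\gamma)}{\theta r_\gamma}\Big)\,\chi\Big(\frac{1-u(z)}\theta\Big)\,\chi\Big(\frac{r_\gamma}{4L\,\delta^K(z)}\Big),\qquad
s(\gamma,z)=\frac{a(\gamma,z)}{\theta'\vee\int_{\Bb(z,L)}a(\gamma,\cdot)\,dm}.
\]
Here $\theta'=\theta'(L)>0$ is chosen so that $\int a(\gamma,\cdot)\,dm\ge\theta'$ whenever $\gamma$ meets $\Cc$ at a point where $\delta^K\ge r_\gamma/2L$. This is possible by the H\"older continuity of $u$. We claim that $\int s(\gamma,z)\,m(dz)$ may replace $\one\{\gamma\cap\Cc\ne\emptyset\}$, with a total expected error $\eps(L)\Delta$, where $\eps(L)\to0$ as $\ell\to\infty$ and then $L\to\infty$.

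For dyadic $r$, assign each loop with $r\le r_\gamma<2r$ to a square $b$ of the Euclidean grid of mesh $r$ that it meets. By (L3), each square receives a bounded mass. We always have $\int s\,dm\le CL^2$, and $\int s\,dm\le1$ if the support of $a(\gamma,\cdot)$ has hyperbolic diameter at most $L$. The two quantities agree except in the following three cases.

(i) \emph{The cluster $\Cc$ has a point in $5b$ with $\delta^K<r/L$.} A chain from $T$ to this point crosses $7b\setminus5b$. By Lemma~\ref{lem:count}(b), apart from $O(L^{-1/4}\Delta)$ squares on average, this crossing leaves $\{\delta^K\le r/\sqrt L\}$. So the chain meets a ball $\Bb_z$ with $\delta^K(z)\ge cr/\sqrt L$, and later reaches hyperbolic distance $\frac14\log L-C$ from $z$.

The number of squares associated with $z$ may be as large as $C\log L$. So we apply this argument with $\sqrt L$ replaced by a constant $L_0$. The exceptional squares then number $O(L_0^{-1/2}\Delta)$, and each $z$ is associated with $O(\log L_0)$ squares. By Lemmas~\ref{lem:ncprox}(c) and~\ref{lem:count}(a), the other squares number $o(\Delta)$ as $L\to\infty$. Letting $L_0\to\infty$ afterwards, we see that case (i) concerns $o(\Delta)$ squares.

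(ii) \emph{There are two points $z,z'$ over $7b$, at hyperbolic distance at least $L$, at which $u\ge1/2$ and $\delta^K\ge r/8L$.} Then $\Cc$ meets both $x+H_{Cy}$ and $x'+H_{Cy'}$. Up to changing $C$, we may take $z,z'\in\Nc$. Say that $y'\le y$, and put $d=\max(y,|x-x'|)$, so that $y'/d\le Ce^{-L/2}$. If $d\le C'y$, we use only the connection to $x'+H_{Cy'}$. Otherwise, we apply Lemma~\ref{lem:decouple}(b) to $x+H_{d/3}$ and $x+H^{3d}$, with $E$ the event that $x'+H_{Cy'}$ is connected to $x'+H^{d/3}$. In both cases the probability is at most $Ce^{-L/10}\omega(z,T)^{1-\sigma}$. Each square has $O(L^2)$ such points of $\Nc$. By Lemma~\ref{lem:count}(a), the error from case (ii) is at most $CL^Ce^{-L/10}\Delta$.

(iii) \emph{The loop misses $\Cc$, although $a(\gamma,\cdot)\not\equiv0$.} Then $\gamma$ visits both $\{u\ge1-\vartheta\}$ and $U^c$, where $\vartheta=C\sqrt{L\theta}$. Root $\gamma$ uniformly. With probability at least $1/2$, both visits occur in the first three quarters of its lifetime, where a bridge has bounded density with respect to Brownian motion. A Brownian motion started in $\{u\ge1-\vartheta\}$ leaves $U$ before hitting $\Cc$ with probability at most $\vartheta$. By time reversal and the Cauchy--Schwarz inequality, these loops have mass at most $C\sqrt\vartheta$ per square. They occur only for squares over which $u\ge1/2$ at some point with $\delta^K\ge r/8L$, and there are $O(\Delta\log L)$ such squares on average. This proves the claim.

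\emph{Step 2: the local density.} For $\psi\in\Sc$ and $u\in\Uc$, define $s(\gamma,i)$ as above, with $\psi$ in place of $f^K$, and put
\[
\Psi(\psi,u)=\int\one\{\gamma\not\subset\psi(\Hb)\}\,s(\gamma,i)\,\mu(d\gamma),\qquad F_L(\psi)=\int\Psi(\psi,u)\,\nu(du).
\]
Only a set of loops of bounded mass contributes. By the Beurling estimate, the indicator is continuous in measure under locally uniform convergence of $\psi$. So $\Psi$ is jointly continuous, $\Psi(\psi,\cdot)$ is a test function, and $F_L\in C(\Sc)$. Apply Corollary~\ref{cor:bubble}(a) in the chart $\zeta\mapsto f^K(x+y\zeta)$. Since $\Sc$ is compact, it gives, uniformly in $z\in\Zc_K$,
\[
\Eb\Big[\int\one\{\gamma\not\subset U\}\,s(\gamma,z)\,\mu(d\gamma)\Bigm|K\Big]=F_L(f^K_z)\,\tau^K(z)+o(ye^{-\rho}).
\]

If $z$ satisfies \eqref{eq:typ2}, then all loops with $s(\gamma,z)>0$ are among those we kept, and $V(j(\gamma))=V(j^K(z))+o(1)$. The points outside $\Zc_K$ that receive a share are negligible. Indeed, they lie within distance $C(L)y$ of $I_K$. Those with $k-\log y\le\ell^{2/3}$ occupy $o(\ell)$ scales. Those with $k-\log y\ge5(J+1)\ell$ are covered by $O(e^{2(J+1)\ell})$ balls, each reached with probability at most $Ce^{k-\rho-4(J+1)\ell}$. Therefore
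\[
\partial_tq_t(f,\rho)=\Mb\big[V(j^K(z))\,q^K(z)\,F_L(f^K_z)\big]+O(\eps(L))+o(1).
\]

\emph{Step 3.} The weight $V(j^K)q^K$ is bounded. By Proposition~\ref{prop:factor} and the homogeneity of $w$, it has small oscillation. So Proposition~\ref{prop:transfer} allows us to replace $F_L$ by $\Pi(F_L)$. Finally, take $t=0$, for which \eqref{eq:H} holds, and choose $V\ge0$, $f$ and $\rho$ such that $\Mb[V(j^K)q^K]\ge c$. As the left-hand side does not depend on $L$, the numbers $\Pi(F_L)$ converge when $L\to\infty$. Their limit is $c_1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:riccati}}\label{sec:riccati}

\subsection{The Riccati equation}

We first compute the law of the size of $K$. Fix a continuous bump function $\psi\ge0$ with integral $1$. In the chart obtained from $z\mapsto-e^u/z$, the quantity $e^{-u}|I_K|$ is, up to a constant factor and a negligible error, the normal derivative of $u_K$ at $0$. This derivative is a continuous function from $\Uc$ to $[0,\infty]$. Indeed, where it is finite, the connected set stays away from $0$, and we can use reflection. So Corollary~\ref{cor:bubble}(a) gives a universal constant $c_2\ge0$ such that, under \eqref{eq:H} and for $\sqrt\ell\le u\le a\ell$,
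\begin{equation}\label{eq:size}
\Eb\big[|I_K|\,\psi(\log|I_K|-u)\big]=c_2\,q_t(f,u)+o(1).
\end{equation}

Put $\beta=c_1c_2/2$. We prove the theorem with $\beta$ in place of $1/3$, and identify $\beta$ afterwards. So suppose that $g_1'=g_1^2+\beta V$ has a global solution vanishing near $-\infty$. Let $g_t$ solve $g_t'=g_t^2+\beta tV$ with the same initial condition. By comparison, $g_t\le tg_1$, so $g_t$ is global too. Differentiating in $t$ gives $\partial_tg_t=\beta W_t$, where
\[
W_t(j)=\int_{-\infty}^jV(j')\exp\Big(2\int_{j'}^jg_t\Big)\,dj'.
\]
Define
\[
\Phi_t(u,\rho)=\exp\Big(\frac2\ell\int_u^\rho g_t(j(ie^{u'}))\,du'\Big).
\]
Then
\begin{equation}\label{eq:dPhi}
\partial_t\Phi_t(0,\rho)=\frac{2\beta}\ell\int_0^\rho\Phi_t(0,u)\,W_t(j(ie^u))\,\Phi_t(u,\rho)\,du.
\end{equation}

Choose $\Lambda$ to be at least twice $c_*\exp(2\sup g_1)$, and at least twice $\sup_\rho e^\rho\Pb(H_1\lra H^{e^\rho})$ for the critical soup. We also take $\Lambda\ge2e^{10}$. Let $t_\ell$ be the largest $t\le1$ such that \eqref{eq:H} holds on $[0,t]$. Fix a constant $A\ge1+\sigma\ell+2\sup_t\|g_t\|_\infty$, and put
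\[
E_\ell(t)=\sup_{f,\ \rho\ge\sqrt\ell}e^{-A\rho/\ell}\,\big|q_t(f,\rho)-\Phi_t(0,\rho)\big|.
\]
By \eqref{eq:cstar}, we have $E_\ell(0)=o(1)$. For $t\le t_\ell$, Lemma~\ref{lem:decouple}(a) shows that the values $\rho\ge a\ell$ contribute at most $Ce^{-a}$ to the supremum.

Let $t\le t_\ell$ and $\rho\le a\ell$. In the chart $f^K$, the target lies between the half-planes $x+H^{e^\rho\pm Ce^k}$. So $q^K(z)$ can be estimated from the definition of $E_\ell(t)$, along the vertical line above $z$. Above height $Ce^k$, Koebe's theorem gives $\delta^K(x+iy')\asymp\delta(iy')$. Below this height, we use \eqref{eq:typ1}. Hence, outside a set of $\Mb$-mass $o(1)$, whenever $j^K(z)\ge-J$,
\[
q^K(z)=\Phi_t(k,\rho)\exp\Big(2\int_{j^K(z)}^{j(ie^k)}g_t\Big)+O\big(E_\ell(t)\,e^{A(\rho-k)/\ell}\big)+o(1).
\]
Insert this in Proposition~\ref{prop:derivative}. By \eqref{eq:typ1}, the integral over $\Zc_K$ of the main term is $\ell\,|I_K|\,\Phi_t(k,\rho)\,W_t(j(ie^k))$, up to a negligible error. The factor multiplying $|I_K|$ varies slowly with $k$, so \eqref{eq:size} applies. We get
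\[
\partial_tq_t(f,\rho)=\frac{2\beta}\ell\int_{\sqrt\ell}^\rho q_t(f,u)\Big(W_t(j(ie^u))\,\Phi_t(u,\rho)+O\big(E_\ell(t)e^{A(\rho-u)/\ell}\big)\Big)\,du+o(1).
\]

Subtract \eqref{eq:dPhi}. We have $q_t(f,u)\le Ce^{(A-1)u/\ell}$ and $\Phi_t(u,\rho)\le e^{(A-1)(\rho-u)/\ell}$. Therefore
\[
\big|\partial_t\big(q_t(f,\rho)-\Phi_t(0,\rho)\big)\big|\le CE_\ell(t)\,e^{A\rho/\ell}+o(1),
\]
where $C$ does not depend on $a$. Thus $E_\ell(t)\le C\int_0^tE_\ell+Ce^{-a}+o(1)$ for every $a$. By Gr\"onwall's lemma, $E_\ell(t)=o(1)$ uniformly on $[0,t_\ell]$.

It follows that the bound in \eqref{eq:H} holds at time $t_\ell$ with the constant $\Lambda/2+o(1)$ when $\sqrt\ell\le\rho\le\ell$. The same is true for $10\le\rho\le\sqrt\ell$, by Lemma~\ref{lem:pivotal} and \eqref{eq:Sigma}, and it is trivial for $\rho\le10$. For fixed $\ell$, the law of $\Lc_t$ is continuous in $t$ for the total variation distance, uniformly in $D$. Hence $t_\ell=1$ for large $\ell$, and the theorem holds with $\beta$ in place of $1/3$. We have also shown that \eqref{eq:H} holds, with a constant $\Lambda$ that depends only on $\sup g_1$.

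\subsection{The value of the coefficient}

Fix $a<J$, and let $\rho=a\ell$. Take $V$ with values in $[-1,0]$, equal to $-1$ on $[-J,0]$ and to $0$ below $-J-1$. The solution $g$ is global, and it tends to $-\sqrt\beta$ on $[-a-1,0]$ as $J\to\infty$. Use the chart $f(z)=\frac12(z-ie^\rho)/(z+ie^\rho)$, for which $\delta(ie^u)\asymp e^{u-\rho}$ when $u\le\rho$. By what we have proved,
\begin{equation}\label{eq:match}
\lim_{J\to\infty}\lim_{\ell\to\infty}e^\rho\,\Pb(H_1\lra H^{e^\rho}\text{ in }\Lc_V)=c_*e^{-2a\sqrt\beta}.
\end{equation}

Let $\Lc^-$ be the soup with constant intensity $1/2-\ell^{-2}$. It is obtained from $\Lc_V$ by removing loops with $j(\gamma)\le-J$. Let $K$ be the cluster of $H_1$ in $\Lc^-$, and suppose that its radius $e^k$ is at most $e^{\rho-5}$. The map $\varphi_K$ sends the region reached by the removed loops that touch $K$ into a layer of length $Ce^k$ and relative height $Ce^{-(J-a)\ell/2}$. Since $\Lc_V$ is dominated by the critical soup, the removal principle and Lemma~\ref{lem:prox} give
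\[
\Pb(H_1\lra H^{e^\rho}\text{ in }\Lc_V)\le\Pb(H_1\lra H^{e^{\rho-5}}\text{ in }\Lc^-)+\frac{C\,\Eb[e^{k-\rho};k\le\rho]}{(J-a)\ell}.
\]
The last term is at most $Cae^{-\rho}/(J-a)$. In the other direction, $\Lc_V$ dominates $\Lc^-$.

By \eqref{eq:kappa}, the exponent of $\Lc^-$ is $\xi=1+(2/\sqrt3+o(1))/\ell$. So Lemma~\ref{lem:twoarm} shows that \eqref{eq:match} is comparable to $e^{-2a/\sqrt3}$, with constants that do not depend on $a$. Letting $a\to\infty$ gives $\beta=1/3$. This completes the proof of Theorem~\ref{thm:riccati}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Write $\eps=e^{-\ell}$ and $\alpha=1/2+s/\ell^2$, with $s>0$. We show that for large $\ell$ there is no percolation if $s<3\pi^2$, and there is percolation if $s>3\pi^2$. The statement about $L(\alpha)$ then follows by scaling and monotonicity.

\subsection{Below the threshold}

Let $s<3\pi^2$, and choose $\eta>0$ with $(1+\eta)\sqrt{s/3}<\pi$. Put
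\[
g(j)=\sqrt{s/3}\,\tan\Big(\sqrt{s/3}\,\Big(j+\frac{1+\eta}2\Big)\Big),\qquad j\in[-1-\eta,0].
\]
Extend $g$ smoothly so that it vanishes near $-\infty$, and let $V=3(g'-g^2)$. Then $V=s$ on $[-1-\eta,0]$, and \eqref{eq:H} holds for $\Lc_V$.

Fix $M$ large and shrink our soup by the factor $M$. In the disk $D=B(0,1/2)$, it is dominated by $\Lc_V$ when $\ell$ is large. If one of its clusters joins $B(0,1/4)$ to $\partial D$, then loops contained in $D$ join $B(0,1/4)$ to a point within $1/M$ of $\partial D$. By Lemma~\ref{lem:ncprox}(b), this has arbitrarily small probability when $M$ and then $\ell$ are large. The model has finite range, so a block argument \cite{LSS} shows that all its clusters are bounded.

\subsection{Above the threshold: large two-point functions}

Let $s>s'>3\pi^2$, and choose $\eta>0$ with $\pi\sqrt{3/s'}<1-4\eta$.

\begin{lemma}\label{lem:large}
Fix $Q_0>0$, and let $\ell$ be large. In any simply connected domain of diameter at most $1$, consider the loops of diameter at least $e^{-\ell}$, with intensity $1/2+s'/\ell^2$. If $\eta\ell/4\le d_h(x,y)\le\eta\ell/3$ and $\delta(y)\ge e^{-\eta\ell/20}$, then
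\[
\Pb\big(\Bb(x,1/5)\lra\Bb(y,1/5)\big)\ge Q_0\,e^{-d_h(x,y)}.
\]
\end{lemma}

\begin{proof}
Let $A_+$ and then $A_-$ be large. By the choice of $\eta$, there is a smooth function $g$ with values in $[-A_-,A_+]$ that satisfies $g'\le g^2+s'/3$ and
\[
g=0\text{ on }(-\infty,-1+\eta],\qquad g=-A_-\text{ on }[-1+2\eta,-1+3\eta],\qquad g=A_+\text{ on }[-\eta,0].
\]
Let $V=3(g'-g^2)$, so that $V\le s'$. Let $\Lc^-$ be $\Lc_V$ without the loops of Euclidean diameter less than $e^{-\ell}$. It suffices to prove the bound for $\Lc^-$.

Choose a chart with $x=i$ and $y=ie^\rho$, and put $T=H^{e^{\rho+5}}$. By \eqref{eq:koebe}, we have $j\ge-\eta$ along the geodesic. So Theorem~\ref{thm:riccati} gives
\begin{equation}\label{eq:big}
\Pb(H_1\lra T\text{ in }\Lc_V)\ge c\,e^{A_+\eta/2-\rho},
\end{equation}
with a universal $c$. We show that removing the small loops changes little. Let $K$ be the cluster of $H_1$ in $\Lc^-$, and suppose that its radius $e^k$ is at most $e^\rho$. In the chart $f^K$, let $Y=\{\delta^K\le e^{-\ell}\}\cap H_{5e^k}$. By the removal principle, we need to bound $\Pb(T\lra Y)$ for $\Lc_V$. Below, $C_+$ denotes constants that depend on $A_+$ and $\eta$, but not on $A_-$.

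Put $y_1=\exp(k-\ell(j(ie^k)+1-\eta/2))$, and cover $Y$ by $O(e^k/y_1)$ half-planes $x_1+H_{y_1}$, with $x_1\in y_1\mathbb Z$. The part of $Y$ above height $y_1/2$ needs no separate treatment: it lies above intervals where \eqref{eq:makarov} shows that the scale is atypical at that height, and we cover it by the corresponding larger half-planes. Call $x_1+H_{y_1}$ \emph{typical} if $j^K(x_1+iy')$ is within $\eta/10$ of $j(ie^k)-\ell^{-1}(k-\log y')$ for all $y'\in[y_1,e^k]$. By \eqref{eq:makarov} with $p=2$ at finitely many heights, and by \eqref{eq:koebe}, the other half-planes, together with the part of $Y$ above height $y_1/2$, can be covered by half-planes of total radius $O(\ell^{-2}e^k)$. So they contribute $O(\ell^{-2}e^{k-\rho})$.

Consider a typical half-plane and rescale it to $H_1$. By \eqref{eq:koebe}, the points of $Y'=Y\cap H_1$ are at hyperbolic distance at least $\eta\ell/6$ from $i$. In a chain from $T$ to $Y'$, mark the two ends and one common point of each pair of consecutive loops. Consider the last marked point outside $H_3$, the next marked point, and the loop through both. By the Mecke formula, the BK inequality and (L2),
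\[
\Pb(T\lra Y')\le C\sum_{u,v}\Pb(T\lra\Bb_u)\,e^{-2d_h(u,v)}\,\Pb(\Bb_v\lra Y').
\]
Here $u,v\in\Nc$ satisfy $\Bb_u\not\subset H_3$ and $\Bb_v\cap H_3\ne\emptyset$. The sum $\sum_{u,v}(\im u)^{1-\sigma}e^{-2d_h(u,v)}$ converges, with exponential tails in $d_h(i,u)+d_h(i,v)$. So, up to an error exponentially small in $\ell$, we may keep only $u,v\in\Bb(i,n)$, where $n=\eta\ell/100$.

For such $v$, the loops contained in $\Bb(v,10n)$ satisfy $j(\gamma)\le-1+\eta$, so their intensity is exactly $1/2$. By (L2), the loops that join $\Bb(v,n)$ to $\Bb(v,10n)^c$ have exponentially small mass. Hence Lemma~\ref{lem:prox} gives $\Pb(\Bb_v\lra Y')\le C/(\eta\ell)$. For such $u$, the vertical line above $u$ spends a hyperbolic length at least $\eta\ell/2$ in the region where $j^K\in[-1+2\eta,-1+3\eta]$. Hence Theorem~\ref{thm:riccati} gives $\Pb(T\lra\Bb_u)\le C_+e^{-A_-\eta}\,y_1e^{-\rho}\im u$.

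Summing over the half-planes, we get
\[
\Pb(T\lra Y)\le\big(C_+e^{-A_-\eta}+o(1)\big)\,\ell^{-1}e^{k-\rho}.
\]
Since $\Eb[e^k;k\le\rho]\le C_+\ell$, the average of this bound is less than half the right-hand side of \eqref{eq:big} when $A_-$ is large. Therefore
\[
\Pb(H_1\lra H^{e^\rho}\text{ in }\Lc^-)\ge\tfrac c2\,e^{A_+\eta/2-\rho}.
\]
The soup $\Lc^-$ is locally critical near $x$ and near $y$. So Corollary~\ref{cor:bubble}(c), applied at one end and then at the other, replaces the two half-planes by the two balls at the cost of a universal factor. It remains to take $A_+$ large.
\end{proof}

\subsection{Above the threshold: percolation}

We now show that a large two-point function leads to percolation after a small further increase of the intensity. From here on, all loops have Euclidean diameter at least $e^{-\ell}$, and the intensity $\alpha$ is constant. Put $\lambda=\eta\ell/200$. For points of a domain $D$, let $S(x)=\overline B(x,\delta(x))$ and $T(y)=\overline B(y,\delta(y)/2)$ be Euclidean discs. They contain the hyperbolic balls of radius $1/5$.

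For $0\le n\le3\lambda$, let $\Pc(\alpha,Q,n)$ be the following statement: in every simply connected domain of diameter at most $1$,
\[
\Pb(S(x)\lra T(y))\ge Qe^{-d_h(x,y)}\quad\text{whenever }\delta(y)\ge e^{-10\lambda+3n}\text{ and }50\lambda+n\le d_h(x,y)\le60\lambda.
\]
Lemma~\ref{lem:large} gives $\Pc(1/2+s'/\ell^2,Q_0,0)$.

\begin{lemma}\label{lem:lower}
Assume $\Pc(\alpha,Q,n)$, and let $\delta(y)\ge2e^{-10\lambda+3n}$. Let $K\subset\overline D$ be compact and connected, and suppose that it meets $\partial D$, misses $T(y)$, and contains a point within hyperbolic distance $k\le2\lambda$ of $y$. Consider the cluster of $T(y)$ for the soup in $D\setminus K$. Then the loops in $D$ that meet both this cluster and $K$ have expected mass at least $cQ\lambda e^{-k}$.
\end{lemma}

\begin{proof}
Let $U$ be the component of $D\setminus K$ that contains $y$. Let $G$ and $G_U$ be the Green's functions of $D$ and $U$ with pole $y$, and put $b=\max_KG$, so that $ce^{-k}\le b\le C$. The function $G-G_U$ is harmonic in $U$, with values in $[0,b]$. At $y$ it is at least $cb^2$, because Brownian motion from $y$ hits $K\cap\{G\ge b/2\}$ with probability at least $cb$.

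Let $i\in[53\lambda,60\lambda]$ be an integer. On the hyperbolic circle of $U$ with center $y$ and radius $i$, a fraction at least $cb$ of the points therefore satisfies $G\ge cb^2$. By \eqref{eq:koebe}, these points are at Euclidean distance at least $ce^{-18\lambda}$ from $\partial D$. Choose $ce^{i-k}$ of them that are $1$-separated in $U$, and write $r(x)=\dist(x,\partial U)$. Comparing areas shows that all but $Ce^{38\lambda}$ of them satisfy $r(x)\le e^{-19\lambda}$. We keep only these.

For each remaining point $x$, consider the loops in $B(x,3r(x))$ that surround $B(x,2r(x))$. They have mass $c$, they lie in $D$, and they meet $K$. By \eqref{eq:koebe}, their diameter exceeds $e^{-\ell}$. Each loop is obtained from boundedly many points $x$. By $\Pc(\alpha,Q,n)$ in $U$, the cluster of $T(y)$ reaches $\overline B(x,r(x))$ with probability at least $Qe^{-i}$, and it then meets all these loops. Summing over $x$ and $i$ proves the lemma.
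\end{proof}

\begin{lemma}\label{lem:double}
Let $n'$ be an integer with $6\le n'\le\lambda+1$ and $n+n'\le3\lambda$. Then $\Pc(\alpha,Q,n)$ implies $\Pc(\alpha+C/(Q\lambda n'),4Q,n+n')$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be as in the conclusion, and put $\rho=d_h(x,y)$ and $K=\Cc(S(x))$. For $3\le k\le n'$, let $y_k$ be the point at distance $k$ from $y$ on the geodesic to $x$. By \eqref{eq:koebe}, the hypothesis applies to the pair $(x,y_k)$. So, at any intensity at least $\alpha$, the set $K$ meets $T(y_k)$ with probability at least $Qe^{k-\rho}$.

Suppose that $\Pb(S(x)\lra T(y))\le4Qe^{-\rho}$. Then $K$ meets $T(y_k)$ and misses $T(y)$ with probability at least $\frac12Qe^{k-\rho}$. Apply Lemma~\ref{lem:lower} with the smallest $k$ for which this happens. By Russo's formula,
\[
\partial_\alpha\Pb(S(x)\lra T(y))\ge cQ\lambda\sum_{k=3}^{n'}e^{-k}\,Qe^{k-\rho}\ge c'Q^2\lambda n'e^{-\rho}.
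\]
So the probability reaches $4Qe^{-\rho}$ once $\alpha$ has increased by $4/(c'Q\lambda n')$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:double} with $n'=\lceil2^{-i}\lambda\rceil$ for $i=0,1,\dots$, as long as $2^{-i}\lambda\ge6$. The $i$-th step raises the intensity by at most $C2^{-i}/(Q_0\lambda^2)$. So we obtain $\Pc(\alpha_1,cQ_0\lambda^2,3\lambda)$, with
\[
\alpha_1\le\frac12+\frac{s'}{\ell^2}+\frac C{Q_0\lambda^2}.
\]

Let $D$ be the rectangle $(0,5/6)\times(0,1/6)$. Let $S$ be its vertical cross-section at abscissa $1/6$, and let $y=(3/4,1/12)$. For $\alpha\ge\alpha_1$, Lemma~\ref{lem:lower} with $K=\Cc(S)$ and Russo's formula give
\[
\partial_\alpha\Pb(S\lra T(y))\ge cQ_0\lambda^3\big(1-\Pb(S\lra T(y))\big).
\]
Hence, at intensity $\alpha_1+1/(Q_0\lambda^2)$, the loops in $D$ cross its central three fifths lengthwise with probability at least $1-e^{-c\lambda}$. If $Q_0$ is large enough, this intensity is less than $1/2+s/\ell^2$. All the loops used have diameter in $[e^{-\ell},1]$. Crossings of translated and rotated copies of $D$ form a finitely dependent percolation with density close to $1$, and by \cite{LSS} they produce an unbounded cluster.
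\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahlfors} L.~V.~Ahlfors. \emph{Conformal invariants: topics in geometric function theory}. McGraw-Hill, 1973.

\bibitem{vdB} J.~van den Berg. A note on disjoint-occurrence inequalities for marked Poisson point processes. \emph{J. Appl. Probab.} 33, 1996.

\bibitem{BGNQ} Y.~Bi, Y.~Gao, P.~Nolin and W.~Qian. Arm events in critical planar loop soups. arXiv:2509.25024.

\bibitem{BCL} T.~van de Brug, F.~Camia and M.~Lis. Random walk loop soups and conformal loop ensembles. \emph{Probab. Theory Related Fields} 166, 2016.

\bibitem{CNS} J.~L.~Cardy, M.~Nauenberg and D.~J.~Scalapino. Scaling theory of the Potts-model multicritical point. \emph{Phys. Rev. B} 22, 1980.

\bibitem{DGHMT} H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu and V.~Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021.

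\bibitem{Eng} J.~Enguehard. Sharp crossing exponents, truncated percolation, and boundary excursions in the Brownian loop soup. arXiv:2611.35214.

\bibitem{GNQ1} Y.~Gao, P.~Nolin and W.~Qian. Percolation of discrete GFF in dimension two I. Arm events in the random walk loop soup. arXiv:2409.16230.

\bibitem{GNQ2} Y.~Gao, P.~Nolin and W.~Qian. Percolation of discrete GFF in dimension two II. Connectivity properties of two-sided level sets. arXiv:2409.16273.

\bibitem{GNQ} Y.~Gao, P.~Nolin and W.~Qian. Up-to-constants estimates on four-arm events for simple conformal loop ensemble. arXiv:2504.06202.

\bibitem{GPS} C.~Garban, G.~Pete and O.~Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.} 26, 2013.

\bibitem{KLSS} D.~B.~Kaplan, J.-W.~Lee, D.~T.~Son and M.~A.~Stephanov. Conformality lost. \emph{Phys. Rev. D} 80, 2009.

\bibitem{Kesten} H.~Kesten. Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.} 109, 1987.

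\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson process}. Cambridge University Press, 2017.

\bibitem{Lawler} G.~F.~Lawler. \emph{Conformally invariant processes in the plane}. American Mathematical Society, 2005.

\bibitem{LW} G.~F.~Lawler and W.~Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128, 2004.

\bibitem{LSS} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey. Domination by product measures. \emph{Ann. Probab.} 25, 1997.

\bibitem{Lupu} T.~Lupu. Loop percolation on discrete half-plane. \emph{Electron. Commun. Probab.} 21, 2016.

\bibitem{Makarov} N.~G.~Makarov. On the distortion of boundary sets under conformal mappings. \emph{Proc. London Math. Soc.} 51, 1985.

\bibitem{Pom} Ch.~Pommerenke. \emph{Boundary behaviour of conformal maps}. Springer, 1992.

\bibitem{RS} S.~Rohde and O.~Schramm. Basic properties of SLE. \emph{Ann. of Math.} 161, 2005.

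\bibitem{SZ} O.~Schramm and W.~Zhou. Boundary proximity of SLE. \emph{Probab. Theory Related Fields} 146, 2010.

\bibitem{SW} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176, 2012.

\bibitem{WW} W.~Werner and H.~Wu. From CLE($\kappa$) to SLE($\kappa,\rho$)'s. \emph{Electron. J. Probab.} 18, 2013.

\bibitem{Zhan} D.~Zhan. Reversibility of chordal SLE. \emph{Ann. Probab.} 36, 2008.

\end{thebibliography}

\end{document}
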